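\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{The Hausdorff dimension of the tangent cones at infinity of Ricci-flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pan and Wei answered a question of Cheeger and Colding by showing that a Gromov-Hausdorff limit of manifolds with positive Ricci curvature can have non-integer Hausdorff dimension. We show that the Einstein equation does not prevent this. We construct a complete Ricci-flat manifold of dimension $13$ whose tangent cone at infinity has a regular set of dimension $5$ and a singular set of Hausdorff dimension strictly between $5$ and $6$. Moreover, every real number $d\ge 5$ is the Hausdorff dimension of a limit of complete Ricci-flat manifolds of a fixed dimension.
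\end{abstract}

\section{Introduction}
Let $(M,g)$ be a complete Riemannian manifold with nonnegative Ricci curvature. The rescalings $(M,\lambda^2g)$ form a precompact family in the pointed Gromov-Hausdorff topology, and their limits as $\lambda\to0$ are the tangent cones at infinity of $(M,g)$. They are examples of Ricci limit spaces, that is, limits of complete manifolds of a fixed dimension with a common lower Ricci bound. A point of such a space is regular if its tangent cone is unique and Euclidean, and singular otherwise.

A noncollapsed limit has the same Hausdorff dimension as the manifolds \cite{CC1}. In a collapsed limit, the tangent cone at almost every point, for the limit measure, is a Euclidean space of one fixed dimension \cite{CN}. Cheeger and Colding \cite{CC2} asked whether the singular set can have larger Hausdorff dimension than the regular set, and whether the Hausdorff dimension of the space must be an integer. For lower Ricci bounds the answer is as follows.

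\begin{thm}[\cite{PW}]\label{thm PW}
For every real $d>2$ there is a complete manifold with positive Ricci curvature having a tangent cone at infinity whose regular set has Hausdorff dimension $2$ and whose singular set has Hausdorff dimension $d$.
\end{thm}

These limits are Grushin half-planes \cite{DHPW}. The manifolds are warped products, in which a sphere factor with large positive curvature allows another direction to shrink quickly. Their Ricci curvature becomes unbounded under rescaling. As far as we know, the question has remained open for limits of Einstein manifolds. Our main result answers it for Ricci-flat manifolds.

\begin{thm}\label{main1}
There is a complete Ricci-flat manifold of dimension $13$ with a unique tangent cone at infinity, whose Hausdorff dimension $d$ satisfies $5<d<6$. The regular set of this cone has dimension $5$, and its singular set has dimension $d$.
\end{thm}

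The limit space is explicit. For $\alpha>0$, let $\G_\alpha$ be the completion of
\begin{align*}
\big((0,\infty)\times\R^4,\ dr^2+r^{-2\alpha}|dx|^2\big).
\end{align*}
It is a closed half-space whose boundary has Hausdorff dimension $4(1+\alpha)$. In Theorem \ref{main1} the cone is $\G_\alpha$ with $\alpha$ close to $5/19$. If we allow other dimensions, we obtain the following.

\begin{thm}\label{main2}
For a dense set of $\alpha\in(0,\frac12)$, the space $\G_\alpha$ is the tangent cone at infinity of a complete Ricci-flat manifold. For every $\alpha\in(0,\frac12)$ it is a pointed Gromov-Hausdorff limit of complete Ricci-flat manifolds of a fixed dimension. Every real number $d\ge5$ is the Hausdorff dimension of a limit of such manifolds.
\end{thm}

Our starting point is the idea of Hattori \cite{Hattori}. He considered the Gibbons-Hawking metrics with infinitely many centers of \cite{AKL}. Seen from far away, the centers merge into a continuous charge and the circle fibers collapse, so that the potential of this charge determines the tangent cone at infinity. We apply this idea to static metrics, where a charge also makes the directions along which it is spread shrink at infinity.

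Static metrics with a periodic charge on a line are known from the work of Myers, Korotkin and Nicolai, and Khuri, Weinstein and Yamada \cite{Myers,KN,KWY}. They are asymptotic to Kasner metrics. Ozuch \cite{Ozuch} recently found periodic Ricci-flat metrics with Kasner asymptotics as blow-up limits of compact Einstein $4$-manifolds. These are the closest earlier examples that we know. In the static examples a single direction shrinks, like $r^{-q}$ with $q<1$. This gives a singular set of dimension $1+q<2$ in a half-plane, which is not enough.

The proofs proceed as follows. We take the product of such a periodic metric with a flat torus $T^4$. On a distant hypersurface we insert a small Schwarzschild metric, which closes up the shrinking circle. On the $\Z^4$-cover this is a lattice of centers, and from far away it is a uniformly charged sheet. The Kasner exponents jump across the sheet, and afterwards all four flat directions shrink. Unlike Gibbons-Hawking centers, these centers are subject to a force, which vanishes for just one density of the sheet. We perturb to an exact solution near that density.

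Several techniques are borrowed. Schwarzschild surgery along a short circle goes back to Anderson \cite{Anderson}, and a periodic Green's function joins two collapsed ends in \cite{HSVZ}. The jump is an instance of the thin shell conditions of Israel \cite{Israel}. We use DeTurck's gauge \cite{DeTurck}, and remove it by the maximum principle of \cite{FLW}.

Section \ref{sec models} recalls the two Ricci-flat building blocks, and Section \ref{sec kasner} computes the jump. We define approximate solutions in Section \ref{sec const}, study the linearized equation in Section \ref{sec lin}, and solve the Einstein equation in Section \ref{sec pert}. Section \ref{sec conv} determines the tangent cones at infinity. Their dimension is computed in Section \ref{sec geom}, where the main theorems are deduced.

\section{Weyl metrics and the Schwarzschild metric}\label{sec models}
Fix $0=z_0<z_1<\dots<z_m=1$ such that the numbers $a_i:=z_i-z_{i-1}$ satisfy $a_i=a_{m+1-i}$. Put
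\begin{align*}
\kappa:=\frac12\Big(1-\sum_{i=1}^m a_i^2\Big),\qquad H:=1-\kappa.
\end{align*}
We always assume $\kappa>\frac14$. Every $\kappa\in(\frac14,\frac12)$ occurs for some large odd $m$.

Let $(\rho,z)$ be the cylindrical radius and height in $\R^3$. Let $U_i$ be the periodic Newtonian potential of the intervals $[z_{i-1},z_i]+\Z$ on the axis, normalized as
\begin{align*}
U_i=a_i\log\rho-\sum_{j\ne0}K_0(2\pi|j|\rho)\int_{z_{i-1}}^{z_i}\cos\big(2\pi j(z-z')\big)\,dz'.
\end{align*}
Here $K_0$ is the modified Bessel function. Then $\sum U_i=\log\rho$. Since the $U_i$ are harmonic, we can define $\nu$ by
\begin{align}\label{nu}
\partial_\rho\nu=\frac\rho2\sum_i\big((\partial_\rho U_i)^2-(\partial_zU_i)^2\big)-\frac1{2\rho},\qquad
\partial_z\nu=\rho\sum_i\partial_\rho U_i\,\partial_zU_i.
\end{align}
The function $\nu$ is $1$-periodic in $z$, because $\partial_z\nu\to0$ as $\rho\to\infty$. We normalize it so that, with all derivatives,
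\begin{align}\label{asym}
U_i=a_i\log\rho+O(e^{-\rho}),\qquad \nu=-\kappa\log\rho+O(e^{-\rho})\qquad(\rho\to\infty).
\end{align}
The generalized Weyl metric
\begin{align*}
g_N:=e^{2\nu}(d\rho^2+dz^2)+\sum_{i=1}^m e^{2U_i}d\theta_i^2
\end{align*}
is Ricci-flat. Indeed, when $\sum U_i=\log\rho$, the Einstein equation is equivalent to the harmonicity of the $U_i$ together with \eqref{nu} \cite{ER}. The next fact is known \cite{ER,KWY}, and we include a short proof.

\begin{prop}\label{weyl}
For suitable periods of the $\theta_i$, the metric $g_N$ extends to a complete smooth metric on a manifold $N$ of dimension $m+2$. Near the axis, $e^{-2\nu}$ is comparable to the Euclidean distance from the set of endpoints $\{z_i\}+\Z$.
\end{prop}
\begin{proof}
Near an interior point of $[z_{i-1},z_i]$, the functions $U_i-\log\rho$, $U_j$ $(j\neq i)$ and $\nu$ are smooth in $(\rho^2,z)$. By \eqref{nu}, $\nu-U_i+\log\rho$ is constant on the interval. So there is one period of $\theta_i$ for which this circle closes smoothly over the interval and all of its translates.

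Near $z_i$ put $\rho=r_1r_2$ and $z-z_i=(r_1^2-r_2^2)/2$. Write $U_i=\log r_1+V_i$, $U_{i+1}=\log r_2+V_{i+1}$, and $U_j=V_j$ otherwise, with indices modulo $m$. All $V_j$ are smooth in $(\rho^2,z)$. For $\nu_1:=\nu+\frac12\log(r_1^2+r_2^2)$, equation \eqref{nu} gives
\begin{align*}
d\nu_1=r_2(\partial_\rho V_i\,dr_1-\partial_zV_i\,dr_2)+r_1(\partial_\rho V_{i+1}\,dr_2+\partial_zV_{i+1}\,dr_1)+\cdots,
\end{align*}
where the omitted terms are quadratic in the $dV_j$ and smooth in $(\rho^2,z)$. Hence $\nu_1$ is smooth in $(r_1^2,r_2^2)$. As $e^{2\nu}(d\rho^2+dz^2)=e^{2\nu_1}(dr_1^2+dr_2^2)$ and both cone angles are $2\pi$, the metric is smooth on $\R^2\times\R^2\times T^{m-2}$ near $r_1=r_2=0$. Completeness follows from \eqref{asym}.
\end{proof}

We put $s:=\log\rho$, which is harmonic on $\{\rho>0\}\subset N$.

The second building block is the $6$-dimensional Schwarzschild metric. For $\beta>0$ and $X=(X_0,\dots,X_4)\in\R^5$ with $|X|\ge\beta$, put
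\begin{align*}
u:=\frac{\beta^3}{|X|^3},\qquad g_S:=\Big(\frac{1-u}{1+u}\Big)^2d\tau^2+(1+u)^{4/3}|dX|^2.
\end{align*}
If $\tau$ has period $\tau_0\beta$, where $\tau_0:=2^{8/3}\pi/3$, then $g_S$ is a complete Ricci-flat metric on $S\cong\R^2\times S^4$. The sphere $|X|=\beta$ is called the bolt.

A function of $X$ is harmonic on $S$ when $\sum_j\partial_j((1-u^2)\partial_j\varphi)=0$. Separate variables with the angular factor $X_0/|X|$. The exponents at infinity are $1$ and $-4$, and the solution regular at the bolt cannot decay, by the maximum principle. So there is a harmonic function
\begin{align}\label{phiS}
\varphi_S=X_0\big(1+O(\beta^5|X|^{-5})\big)
\end{align}
on $S$. Its Hessian is not identically zero, since $S$ does not split off a line.

\section{Kasner metrics}\label{sec kasner}
Let $x\in T^4=\R^4/\Z^4$ and $\sigma\in\R$. For a function $Y=(n,y)=(n,y_x,y_z,y_1,\dots,y_m)$ with values in $\R^{m+3}$, put
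\begin{align*}
g[Y]&:=e^{2n}d\sigma^2+e^{2y_x}|dx|^2+e^{2y_z}dz^2+\sum_ie^{2y_i}d\theta_i^2,\\
\zeta(Y)&:=4y_x+y_z+\sum_iy_i-n,\qquad |y|^2:=4y_x^2+y_z^2+\sum_iy_i^2.
\end{align*}
For every such metric we have
\begin{align}\label{lapsigma}
\Delta\sigma=e^{-2n}\partial_\sigma\zeta(Y).
\end{align}

\begin{lem}\label{ode}
If $Y$ depends only on $\sigma$, then $\Ric+\Hess\zeta(Y)$ is diagonal. In the orthonormal frame its entries are $e^{-2n}(-n''+n'^2-|y'|^2)$ in the direction of $\sigma$ and $-e^{-2n}y_j''$ in the other directions.
\end{lem}
\begin{proof}
The entries of $e^{2n}\Ric$ are $-\sum_j(y_j''-n'y_j'+y_j'^2)$, where $y_x$ is counted four times, and $-y_j''-\zeta'y_j'$. Those of $e^{2n}\Hess\zeta$ are $\zeta''-n'\zeta'$ and $\zeta'y_j'$.
\end{proof}

Thus $\Ric+\Hess\zeta=0$ exactly when $y$ is affine and $(e^{-n})''=|y'|^2e^{-n}$. An affine $Y$ with slope $A=(A_n,A_y)$ is a solution if
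\begin{align*}
\mathcal Q(A):=|A_y|^2-A_n^2=0.
\end{align*}
If also $\zeta(A)=0$, it gives a Ricci-flat Kasner metric. By \eqref{asym}, the end of $N\times T^4$ is asymptotic to the Kasner metric with slope
\begin{align*}
A^-:=(H,0,-\kappa,a_1,\dots,a_m).
\end{align*}

The Schwarzschild metric, with $\tau$ proportional to $z$, is obtained from a flat metric by adding to $Y$ the vector
\begin{align*}
F(u):=\Big(\tfrac23\log(1+u),\tfrac23\log(1+u),\log\tfrac{1-u}{1+u},0,\dots,0\Big)=-2uJ+O(u^2),
\end{align*}
where $J:=(-\frac13,-\frac13,1,0,\dots,0)$. Note that $\zeta(J)=0$. Moreover:
\begin{equation}\label{linear}
\parbox{0.8\textwidth}{if $v$ is harmonic in $X$, then the variation $vJ$ solves the linearized equation $\Ric'=0$ at the flat metric.}
\end{equation}
Indeed, $h=2v(d\tau^2-\frac13|dX|^2)$ is harmonic and satisfies $\dv h=\frac12d\tr h$.

A sheet of centers therefore changes the slope by a positive multiple of $J$. We compute
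\begin{align}\label{jump}
\mathcal Q(A^-+cJ)=\tfrac43c(c-c_*),\qquad c_*:=2\kappa-\tfrac12>0.
\end{align}
Put $A^+:=A^-+c_*J$. Its first two entries are
\begin{align}\label{Aplus}
A^+_n=\frac{7-10\kappa}6>0,\qquad A^+_x=-\frac{4\kappa-1}6<0.
\end{align}

\section{Construction}\label{sec const}
Two small constants $L_0,\delta\in(0,\frac14)$, depending only on $N$, will be fixed in Section \ref{sec lin}. Let $\chi$ be a smooth nondecreasing function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

We place the sheet at $s=s_0$, and put $\sigma:=s-s_0$ and $\eta:=e^{-Hs_0/4}$. The construction depends on a parameter
\begin{align*}
p=(p_0,p_1,b)\in E\times E\times\R,\qquad |p|\le\eta,
\end{align*}
where $E:=\{Y\in\R^{m+3};\ y_i=y_{m+1-i}\}$. The symbols $O$, $o$ and $\asymp$ refer to $s_0\to\infty$ and are uniform in $p$.

Choose integers $P=P(s_0)$ such that $\beta:=Pe^{-\kappa s_0}/\tau_0$ satisfies
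\begin{align*}
16\pi^2\beta^3e^{Hs_0}\longrightarrow c_*L_0^4.
\end{align*}
This is possible, with $P\asymp e^{(4\kappa-1)s_0/3}\to\infty$. For $L>0$ define
\begin{align*}
Y^-(\sigma):=(s_0+\sigma)A^-+\big(-\log(1+be^{2H\sigma}),\log L,0,\dots,0\big),\qquad R:=\frac{e^{Hs_0}}{1+b}.
\end{align*}
By \eqref{jump} and the implicit function theorem, there is a smooth function $c=c(p)=c_*+O(\eta)$ for which $A:=(Y^-)'(0)+cJ+p_1$ satisfies $\mathcal Q(A)=0$. It does not depend on $L$. We now determine $L$ by
\begin{align}\label{density}
cL^4=16\pi^2\beta^3R,
\end{align}
and put
\begin{align*}
Y^+(\sigma):=Y^-(0)+R^{-1}p_0+\sigma A,\qquad D:=Y^+-Y^--c\sigma J.
\end{align*}
Both $g[Y^\pm]$ solve $\Ric+\Hess\zeta=0$, and
\begin{align*}
L\to L_0,\qquad A\to A^+,\qquad \beta\asymp R^{-1/3},\qquad\eta\asymp R^{-1/4}.
\end{align*}

The functions $X=(R\sigma,Lx)\in\R\times(\R^4/L\Z^4)$ and $\tau=e^{-\kappa s_0}z$ are orthonormal coordinates for the flat metric $g_0:=g[Y^-(0)]$. We write $|X|$ for the distance from $X=0$. For bounded $X_0$ we have $D=(p_0+p_1X_0)/R+O(R^{-2})$.

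In $(N/P\Z)\times T^4$, the set $\{|X|<L/2\}$ is $B^5\times S^1\times T^m$, and $\tau$ has period $\tau_0\beta$. We replace this set by the part $\{\beta\le|X|<L/2\}$ of $S\times T^m$, and call the resulting manifold $M$. It has dimension $m+6$ and one end. Let $\Gamma$ be the compact group acting on $M$ generated by
\begin{itemize}
\item the rotations and reflections of each $\theta_i$,
\item the maps $z\mapsto z+1$ and $(z,\theta_i)\mapsto(-z,\theta_{m+1-i})$,
\item the permutations and sign changes of $x_1,\dots,x_4$.
\end{itemize}
All tensors on $M$ and on the models are assumed to be $\Gamma$-invariant. Where $\rho>0$, an invariant symmetric $2$-tensor which is independent of $(x,z)$ is diagonal, and its entries in the orthonormal frame form a vector in $E$. For fixed $s_0$ we identify the manifolds belonging to different $p$ by equivariant diffeomorphisms which depend smoothly on $p$ and are the identity away from the bolt. This is used only to speak of continuity in $p$.

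Let $v$ be the Green's function on $\R\times(\R^4/L\Z^4)$ which is harmonic for $X\neq0$, tends to $0$ as $X_0\to-\infty$, and for which $v+2u$ is smooth near $0$. Its flux is $16\pi^2\beta^3$. So \eqref{density} gives
\begin{align}\label{green}
v-c\max\{\sigma,0\}=O(R^{-1}e^{-|X_0|})\quad(|X_0|\ge1),
\end{align}
and $v+2u=O(R^{-1})$ for $|X|\le L/4$, with all derivatives in $X$.

We define a metric $g_p$ on $M$ in three regions.
\begin{itemize}
\item[(i)] For $\sigma\le-2$, take $g_N+L^2|dx|^2$ and divide the coefficient of $d\rho^2$ by $(1+b\chi(s)e^{2H\sigma})^2$. Cut off the error terms of \eqref{asym} in $-3<\sigma<-2$, so as to reach $g[Y^-]$.
\item[(ii)] For $\sigma\ge-2$ and $|X|\ge L/8$, take $g[Y^-+\chi(X_0)D+vJ]$. Cut off the difference \eqref{green} in $\sqrt R/2\le|X_0|\le\sqrt R$, so that the metric is $g[Y^\pm]$ for $\pm X_0\ge\sqrt R$.
\item[(iii)] For $|X|\le L/4$, take $g[Y^-(0)+F(u)+\chi(|X|/2\beta)Z]$, where
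\begin{align*}
Z:=Y^--Y^-(0)+(v+2u)J.
\end{align*}
\end{itemize}
In $L/8\le|X|\le L/4$ the two expressions for $Y$ differ by $F(u)+2uJ=O(R^{-2})$, and we interpolate between them. Near the bolt, $g_p$ is the product of $g_S$ with a flat torus.

Let $\xi_p$ be the gradient of $\log(1+b\chi(s)e^{2H\sigma})$ in region (i), and put
\begin{align*}
\xi_p:=\chi(|X|/2\beta)\,\nabla\zeta\big(Y^-+\chi(X_0)D\big)
\end{align*}
elsewhere.

Next we introduce norms. They depend on a scale function $\ell$ and a weight $w$. On $M$ we take
\begin{align*}
(\ell,w):=\begin{cases}
(\max\{1,e^{Hs}\},\ R^{-2\delta}\ell^\delta)&(\sigma<-1),\\
(|X|,\ \max\{\ell^{-3/2},\ell^{-\delta}\})&(|\sigma|\le1),\\
(Re^{A_n\sigma},\ \ell^{-\delta})&(\sigma>1).
\end{cases}
\end{align*}
Only their sizes up to bounded factors matter. Note that $\sup w\asymp R^{1/2}$. After the short circles are unwrapped, every point $q$ has a chart of fixed radius in which $\ell(q)^{-2}g_p$ is uniformly Euclidean with bounded derivatives. In this chart $\ell$ and $w$ vary by bounded factors. The same is true on each of the models below. For a symmetric $2$-tensor $h$, let $|h|_j(q)$ be the $C^{j,1/2}$ norm of $\ell(q)^{-2}h$ in this chart, and put
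\begin{align*}
\|h\|:=\sup w^{-1}|h|_2,\qquad\|f\|':=\sup w^{-1}\ell^2|f|_0.
\end{align*}
Pointwise bounds on explicit quantities are understood to hold with all derivatives at the scale $\ell$. In this sense $\xi_p=O(\eta/\ell)$ on $M$, and $\xi_p=O(\eta/R)$ for $|\sigma|\le1$.

For $\mu=(\mu_0,\mu_1)\in E\times E$, let $\omega(\mu)$ be the diagonal tensor whose entries in the orthonormal frame of $g_0$ are
\begin{align*}
-\frac{d^2}{dX_0^2}\big(\chi(X_0)(\mu_0+\mu_1X_0)\big).
\end{align*}
It is supported in $1\le X_0\le2$.

\begin{prop}\label{error}
We have $\Ric(g_p)+\frac12\Lie_{\xi_p}g_p=R^{-1}\omega(p_0,p_1)+e_p$, where $\|e_p\|'=O(R^{-3/2})$.
\end{prop}
\begin{proof}
All cutoffs of exponentially small terms give errors smaller than every power of $R^{-1}$, and we disregard them.

In region (i) the left side vanishes if $b=0$. By Lemma \ref{ode} it would also vanish for $s\ge2$ if the error terms of \eqref{asym} were absent. Since $e^{2H\sigma}=O(\ell^2R^{-2})$, we obtain $\ell^2|e_p|_0=O(R^{-2})$. This suffices because $\delta<\frac14$.

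Let $\sigma\ge-2$ and $|X_0|\ge2$. There $Y$ is the sum of an exact solution $Y^\pm$ and $J$ times the function \eqref{green}. For $|X_0|\le\sqrt R$ the metrics $g[Y^\pm]$ differ from $g_0$ by $O(|X_0|/R)$. By \eqref{linear}, $e_p=O(R^{-2}e^{-|X_0|/2})$.

If $|X_0|\le2$ and $|X|\ge L/8$, then $g_p-g_0$ and $\xi_p$ are $O(R^{-1})$. By \eqref{linear} and Lemma \ref{ode}, the linear terms are $R^{-1}\omega(p_0,p_1)+O(R^{-2})$. The other terms are $O(R^{-2})$.

Finally let $|X|\le L/8$. We expand around the Ricci-flat product metric on $S\times T^m$. The function $Z$ and its derivatives in $X$ are $O(R^{-1})$. For $|X|\le4\beta$ this gives $e_p=O(R^{-1}\beta^{-2})$. For $|X|\ge4\beta$, replacing $g_S$ by the flat metric in the linear terms costs $O(R^{-1}u\ell^{-2})$, and the quadratic terms obey the same bound. The flat linear terms are $O(R^{-2})$, by \eqref{linear} and because $\partial_{X_0}^2Y^-=O(R^{-2})$. In both cases
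\begin{align*}
\ell^2|e_p|_0=O(R^{-1}u)=O(R^{-2}w^2)=O(R^{-3/2}w).
\end{align*}
\end{proof}

For a metric $g$ near $g_p$, define
\begin{align*}
\xi(g):=\xi_p+\tr_g(\nabla^{g_p}-\nabla^g),\qquad\Phi_p(g):=\Ric(g)+\tfrac12\Lie_{\xi(g)}g.
\end{align*}
Let $\D$ denote one half of the Lichnerowicz Laplacian, so that $\D=\frac12\nabla^*\nabla+{}$(curvature terms). DeTurck's computation gives
\begin{align}\label{expand}
\Phi_p(g_p+h)=\Phi_p(g_p)+\D_ph+\mathcal N_p(h),\qquad\D_p:=\D_{g_p}+\tfrac12\Lie_{\xi_p}.
\end{align}
As long as $R^{1/2}\|h\|$ and $R^{1/2}\|\tilde h\|$ are small, Taylor's formula in the charts gives
\begin{align}\label{quad}
\|\mathcal N_p(h)-\mathcal N_p(\tilde h)\|'\le CR^{1/2}(\|h\|+\|\tilde h\|)\|h-\tilde h\|.
\end{align}

\section{Linear theory}\label{sec lin}
In this section we solve $\D_ph=f$ up to finitely many obstructions, with bounds independent of $s_0$. We first treat the models and then patch their solutions together.

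We shall also need continuity in $p$. Call a bounded family of linear operators $G_p$ \emph{regular} if $G_{p_j}f_j\to G_pf$ locally uniformly whenever $p_j\to p$, the $f_j$ are bounded in norm, and $f_j\to f$ locally uniformly. For solution operators the convergence is then locally $C^2$, by the Arzel\`a-Ascoli theorem. Compositions and uniformly convergent Neumann series of regular families are regular.

\subsection{Estimates (1)}
The first lemma disposes of the tensors which oscillate along short circles. In it, the manifold is any one of the models used below, possibly with boundary.

\begin{lem}\label{osc}
Let a torus $\T$ of isometries, normalized by $\Gamma$, preserve $\ell$ and $w$. Suppose that each element of $\T$ is the product of an element of $\Gamma$ and $\exp K$, for a generator $K$ of $\T$ with $|K|\le\varepsilon_0\ell$ and $|\nabla K|\le\varepsilon_0$. If $\varepsilon_0$ is small in terms of the bounds in the charts, then for every $f$ with $\T$-average zero there is a unique $h$ of finite norm, with average zero and zero boundary values, such that $\D h=f$. It satisfies $\|h\|\le C\|f\|'$, and the solution operator is regular.
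\end{lem}
\begin{proof}
If $h$ has average zero, then $h$ is the average of $h-t^*h$ over $t\in\T$. Integrating $\Lie_Kh$ gives $|h|\le C\varepsilon_0w\|h\|$. The Schauder estimate $\|h\|\le C(\|\D h\|'+\sup w^{-1}|h|)$ then yields $\|h\|\le C\|\D h\|'$. The same estimate holds for the Dirichlet problem on large compact sublevel sets of $\ell$. There $\D$ is self-adjoint and commutes with averaging, so injectivity implies solvability. An exhaustion gives existence, and uniqueness gives regularity.
\end{proof}

\begin{lem}\label{cyl}
Consider $g_0$ on the whole cylinder $X_0\in\R$, with $\ell=(1+X_0^2)^{1/2}$ and $w=\ell^{-\delta}$. If $L_0$ is small, there is a regular, uniformly bounded operator $f\mapsto(h,\mu)$ with $\D h=f+\omega(\mu)$.
\end{lem}
\begin{proof}
Apply Lemma \ref{osc} to the translations in $(x,z)$. It remains to treat a function $f(X_0)=O(\ell^{-2-\delta})$ with values in $E$. We have $\int\omega(\mu)\,dX_0=-\mu_1$ and $\int X_0\,\omega(\mu)\,dX_0=\mu_0$. So there is a unique $\mu$ for which both moments of $f+\omega(\mu)$ vanish. Integrating twice from $-\infty$ gives $h=O(\ell^{-\delta})$.
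\end{proof}

\begin{lem}\label{end}
We can fix $\delta\in(0,\frac14)$ so that the following holds. Let $Y$ be affine, with values in $E$ and slope close to $A^+$ or $A^-$. Consider $g[Y]$ on $\{\sigma\ge\sigma_0\}$, with $\ell=e^n$ and $w=\ell^{\pm\delta}$. If $e^{y_x-n}$ and $e^{y_z-n}$ are sufficiently small at $\sigma_0$, then $\D$ has a regular, uniformly bounded right inverse.
\end{lem}
\begin{proof}
The two ratios decrease in $\sigma$, so Lemma \ref{osc} applies to the translations in $(x,z)$. On tensors depending only on $\sigma$, the operator $e^{2n}\D$ has constant coefficients in the orthonormal frame. It is $\mathcal P(\partial_\sigma)$ for a quadratic matrix polynomial $\mathcal P$ with leading coefficient $-\frac12$, which depends continuously on the slope. Choose $\delta$ so that, for each of the slopes $A^+$ and $A^-$, no root of $\det\mathcal P$ has real part $\pm\delta A_n$. For nearby slopes, $\mathcal P(\partial_\sigma\pm\delta A_n)$ then has an exponentially decaying fundamental solution, continuous in the slope. Convolution with it gives the inverse.
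\end{proof}

The two complete models are the following.
\begin{itemize}
\item[(a)] $S\times T^m$ with $\beta=1$, $\ell=|X|$ and $w=\ell^{-3/2}$. Here we consider tensors which are also invariant under all rotations of $\tau$.
\item[(b)] $(N/\Z)\times T^4$ with the metric $g_N+L_0^2|dx|^2$, $\ell=\max\{1,e^{Hs}\}$ and $w=\ell^\delta$.
\end{itemize}

\begin{lem}\label{fredholm}
On these models the range of $\D$ is closed and has finite codimension. Its annihilator is determined by smooth invariant solutions of $\D k=0$ with $k=O(\ell^{-3/2})$ in case (a) and $k=O(\ell^{-\delta})$ in case (b). Modulo any finite-dimensional space which together with the range spans everything, $\D$ has a regular bounded right inverse.
\end{lem}
\begin{proof}
Far out on the end, $\D$ has a regular right inverse, given by a Neumann series. In case (a) we start from the Newtonian potential on $\R^5$, and in case (b) from Lemma \ref{end} and \eqref{asym}. Cut off this solution. For the compactly supported remainder, solve the Dirichlet problem for $\frac12\nabla^*\nabla$ on a larger compact domain, and cut off again. We obtain a regular operator $G_0$ such that $\mathcal Kf:=f-\D G_0f$ has support in a fixed compact set and is bounded in $C^{1,1/2}$. So $\mathcal K$ is compact, and the range of $\D$ is closed and has finite codimension.

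Let $\Lambda$ be a bounded functional annihilating the range. Since $\Lambda=\Lambda\mathcal K$, it is determined by its values on smooth compactly supported tensors. On those it is given by an invariant distribution $k$ with $\D k=0$, which is smooth. Take a test tensor in a chart $B$ at a distant point, and average it over the covering translations and the symmetry group. If $\mathcal V$ is the volume of the annulus on which $\ell$ is comparable to its value in $B$, then the resulting sum is of size $\vol(B)/\mathcal V$ times the test tensor. Hence $k$, as a distribution in the chart, is $O(\ell^2/(w\mathcal V))$. Interior estimates give the same bound pointwise, with all derivatives. We have $\mathcal V\asymp\ell^5$ in case (a) and $\mathcal V\asymp\ell^2$ in case (b).

Since $I-\mathcal K$ is Fredholm, we obtain a bounded right inverse $G_1$ modulo the given space. Then $G_0+G_1\mathcal K$ is another one. It is regular, because $\mathcal K$ takes bounded, locally convergent sequences to norm convergent ones.
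\end{proof}

We shall use the following standard fact twice. On a Ricci-flat manifold, $\D k=0$ implies that $\tr k$ and $\dv k$ are annihilated by $\nabla^*\nabla$. If they tend to zero at infinity, they vanish by the maximum principle, and then $\Ric'(k)=0$. If moreover $k=\Lie_Wg$ on an open set, then $\nabla^*\nabla W=0$ there, so $|W|^2$ is subharmonic.

\subsection{Estimates (2)}
The absence of decaying static perturbations of the Schwarzschild metric is known from mode analysis \cite{IK}. We give a direct proof of the version we need, using the cylindrical conformal change of Agostiniani and Mazzieri \cite{AM}.

\begin{prop}\label{kerS}
On model (a), every invariant solution of $\D k=0$ with $k=O(\ell^{-3/2})$ is a multiple of $\Hess\varphi_S$.
\end{prop}
\begin{proof}
The coefficients of $d\theta_i^2$ are decaying harmonic functions, so they vanish. Thus $k$ is a variation of $g_S=f^2d\tau^2+\bar g$ among static metrics, with $\Ric'(k)=0$. We denote variations by dots, and rescale so that the bolt is a unit sphere.

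For a static metric put $t:=\frac13\log\frac{1+f}{1-f}$ and $\hat g:=(1-f^2)^{2/3}\bar g$. The equations $f\Ric_{\bar g}=\Hess f$ and $\Delta_{\bar g}f=0$ become, with respect to $\hat g$,
\begin{align}\label{conf}
\Ric-3\coth(3t)\Hess t+3\,dt^2=3|\nabla t|^2\hat g,\qquad\Delta t=0.
\end{align}
For the Schwarzschild metric, $\hat g$ is the cylinder $dt^2+g_{S^4}$ on $t\ge0$. Bochner's formula and \eqref{conf} give
\begin{align*}
\Delta|\nabla t|^2=2|\Hess t|^2+3\coth(3t)\langle\nabla t,\nabla|\nabla t|^2\rangle.
\end{align*}
Hence the variation $q$ of $|\nabla t|^2$ satisfies $\Delta q=3\coth(3t)\,\partial_tq$. At $t=0$ we have $q=0$, since smoothness at the bolt determines $|df|$ there from the period of $\tau$. The decay of $k$ gives $q=O(e^{3t/2})$. The function $\cosh3t$ solves the same equation, and comparison with $\pm\varepsilon\cosh3t$ shows that $q=0$.

Subtract from $k$ the Lie derivative along $\dot t\,\partial_t$. Then subtract the Lie derivative along a vector field tangent to the spheres, obtained by integration in $t$, so as to remove the mixed components. Both fields are smooth up to $t=0$. Now $\dot t=0$, and since $q=0$, the variation of $\hat g$ is a family $\gamma(t)$ of tensors on $S^4$. The equation $\Delta t=0$ and the mixed part of \eqref{conf} say that $\gamma'$ is trace-free and divergence-free. The tangential part is
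\begin{align}\label{tangential}
\gamma''+3\coth(3t)\gamma'=2\Ric_{S^4}'(\gamma)-6\gamma.
\end{align}

Let $\psi(t)$ be the $L^2$ projection of $\gamma(t)$ to the trace-free and divergence-free tensors. Then
\begin{align*}
\psi''+3\coth(3t)\psi'=(\nabla^*\nabla+2)\psi.
\end{align*}
So $\sinh(3t)\,\partial_t\|\psi\|_{L^2}^2$ is nondecreasing, and it vanishes at $t=0$. Our conformal change and Lie derivatives have only added multiples of $g_{S^4}$ and tangential Lie derivatives to the rescaled tangential part of $k$. Therefore $\psi\to0$ at infinity, and $\psi=0$.

It follows that $\gamma'=0$ and $\gamma=\Lie_Vg_{S^4}+\phi\,g_{S^4}$. The trace of \eqref{tangential} gives $\Delta\phi=-4\phi$, so $\phi\,g_{S^4}=-\Hess\phi$ is also a Lie derivative. Thus, away from the bolt, $k=\Lie_Wg_S$ for a locally bounded vector field $W=\sum W_j(X)\partial_{X_j}$. By averaging we may take $W$ to be $\Gamma$-invariant.

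The second covariant derivative of $W$ is a linear expression in $\mathrm{Rm}\otimes W$ and $\nabla k$. Integration along rays gives first $W=O(\ell)$ and $\nabla W=O(1)$, and then $\partial^2W=O(\ell^{-5/2})$. Hence $W$ is a Euclidean Killing field up to $O(\ell^{-1/2})$. By invariance this field is $a\,\partial_{X_0}$. The function $|W-a\nabla\varphi_S|^2$ is therefore bounded, subharmonic away from the bolt, and tends to zero at infinity. Adding the harmonic function $\varepsilon\log f$ and letting $\varepsilon\to0$, we see that it vanishes.
\end{proof}

For general $\beta$, let $\omega_S$ be the positive multiple of $(1-\chi(|X|/2\beta))\Hess\varphi_S$ with $\|\omega_S\|'=1$.

\begin{prop}\label{invS}
On $S\times T^m$, with $\ell=|X|$, $w=\ell^{-3/2}$ and $P$ large, there is a regular operator $f\mapsto(h,\lambda)$ on $\Gamma$-invariant tensors with $\D h=f+\lambda\omega_S$. It is bounded independently of $\beta$ and $P$.
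\end{prop}
\begin{proof}
By scaling we may take $\beta=1$. The size of $T^m$ plays no role for invariant tensors. The group $\Gamma$ contains the rotation of $S$ through $2\pi/P$, so Lemma \ref{osc} handles the part of $f$ with $\tau$-average zero. For the average, use Lemma \ref{fredholm}, Proposition \ref{kerS} and $\int\langle\omega_S,\Hess\varphi_S\rangle>0$.
\end{proof}

\subsection{Estimates (3)}
\begin{prop}\label{invN}
If $L_0$ is small, then $\D$ has a regular bounded right inverse on model (b).
\end{prop}
\begin{proof}
By Lemma \ref{fredholm}, we must show that an invariant solution of $\D k=0$ with $k=O(\ell^{-\delta})$ vanishes. The curvature of $N$ is bounded, and we take $(2\pi/L_0)^2$ large compared with it. The maximum principle then kills the nonconstant Fourier modes of $k$ in $x$. It also kills the coefficient of $|dx|^2$, which is harmonic. Therefore $k$ is a tensor on $N/\Z$ of the form
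\begin{align*}
k=k_B+2\sum_if_ie^{2U_i}d\theta_i^2,\qquad\tr k=0,\quad\dv k=0,\quad\Ric'(k)=0,
\end{align*}
where $k_B$ is a tensor on the $(\rho,z)$ half-plane. We have $|f_i|\le|k|$ and $|\nabla f_i|\le|\nabla k|$.

We put $k$ into Weyl coordinates. For a Ricci-flat metric of this shape, the product $\rho$ of the warping functions is harmonic on the base surface, so $*d\rho$ is closed. For $g_N$ it equals $dz$. The variation of $\rho$ is $\dot\rho=\rho\sum f_i$. The variation of $*d\rho$ is closed, and we write it as $d\dot z$ with $\dot z$ odd in $z$.

The function $\rho e^\nu$ is bounded near the axis and comparable to $\ell$ at infinity. So the Euclidean gradients of $\dot\rho$ and $\dot z$ are bounded by
\begin{align}\label{lip}
C(|k|+\rho e^\nu|\nabla k|)=O(\ell^{-\delta}).
\end{align}
In particular the period of $d\dot z$ vanishes. Thus $\dot z$ is periodic, Lipschitz up to the axis, and $O(\ell^{-\delta})$.

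Put $W:=\dot\rho\,\partial_\rho+\dot z\,\partial_z$. On $\{\rho>0\}$ the variation $k-\Lie_Wg_N$ preserves $\rho$ and $*d\rho$, and hence the conformal class of the base. It is therefore a variation $(\dot\nu,\dot U_i)$ of Weyl data. The functions $\dot U_i=f_i-WU_i$ are harmonic on $\R^3$ away from the axis, and tend to zero at infinity.

Let $d_i$ be the Euclidean distance to the endpoint $z_i$. The function $\rho\,\partial_\rho U_i$ is bounded, and near $[z_{i-1},z_i]$ we have $\partial_zU_i=\frac12(d_i^{-1}-d_{i-1}^{-1})+O(1)$. Consequently
\begin{align*}
\dot U_i=\frac{\dot z(0,z_{i-1})}{2d_{i-1}}-\frac{\dot z(0,z_i)}{2d_i}+O(1)
\end{align*}
there, and $\dot U_i$ is locally bounded away from the translates of these two endpoints. The axis is removable for bounded harmonic functions, so the only sources of $\dot U_i$ are these point charges. Their sum over a period vanishes, since otherwise $\dot U_i$ would grow logarithmically. Hence
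\begin{align*}
\dot z(0,z_i)=\dot z(0,z_{i-1})=\dots=\dot z(0,0)=0,
\end{align*}
and $\dot U_i=0$. By \eqref{nu}, $\dot\nu$ is constant. Letting $\rho\to\infty$ in $e^{-2\nu}k_{zz}=2(\dot\nu+W\nu+\partial_z\dot z)$ gives $\dot\nu=0$. So $k=\Lie_Wg_N$.

It remains to show that $W=0$. Its components are Lipschitz and vanish at the endpoints, so $|W|$ is bounded near the axis by Proposition \ref{weyl}. Since $\dv W=0$, the integral $\int_0^1\rho e^{2\nu}\dot\rho\,dz$ is independent of $\rho$, and it tends to zero with $\rho$. Thus $\dot\rho$ has a zero on every circle $\rho=\mathrm{const}$, and \eqref{lip} gives $|W|=O(e^\nu)\to0$ at infinity. The maximum principle for $|W|^2+\varepsilon\log\rho$ on $\{0<\rho\le\rho_1\}$, with $\varepsilon\to0$ and then $\rho_1\to\infty$, gives $W=0$.
\end{proof}

\subsection{From the models to $M$}
We now fix $L_0$ as required by Lemma \ref{cyl} and Proposition \ref{invN}.

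\begin{prop}\label{inv}
For large $s_0$ there is a regular family of operators $f\mapsto(h,\lambda,\mu)$ on $M$ such that
\begin{align*}
\D_ph=f+\lambda\omega_S+\omega(\mu),\qquad\|h\|+|\lambda|+|\mu|\le C\|f\|',
\end{align*}
where $C$ is independent of $s_0$ and $p$.
\end{prop}
\begin{proof}
Let $\|f\|'\le1$. The term $\Lie_{\xi_p}$ has operator norm $O(\eta)$, and is included in the errors $o(1)$ below. We work outward from the bolt. Each cutoff on the side facing the bolt is made where $w$ is much larger than the solution being cut off.

First let $\chi_1:=1-\chi(8|X|/L)$. Use Proposition \ref{invS} to solve $\D h_1=\chi_1f+\lambda\omega_S$. On the support of $\chi_1$ the metric $g_p$ is within $O(R^{-1})$ of the model. Therefore
\begin{align*}
f+\lambda\omega_S-\D_p(\chi_1h_1)=f_1+o(1),
\end{align*}
where $f_1:=(1-\chi_1^2)f-[\D,\chi_1]h_1$ vanishes for $|X|\le L/8$ and $\|f_1\|'\le C$.

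Next take a small constant $a>0$, and let $\chi_2:=1-\chi(|\sigma|/a)$. Use Lemma \ref{cyl} to solve $\D h_2=\chi_2f_1+\omega(\mu)$, and put $\tilde h_2:=\chi_2\,\chi(|X|/\sqrt\beta)\,h_2$. On the support of $\tilde h_2$ the metric $g_p$ is within $O(a)+o(1)$ of $g_0$. Near $X=0$ the tensor $h_2$ is bounded in $C^{2,1/2}$ at unit scale, whereas $w\asymp\beta^{-3/4}$ where $|X|\asymp\sqrt\beta$. So the inner cutoff costs $o(1)$, and
\begin{align*}
f_1+\omega(\mu)-\D_p\tilde h_2=f_2+O(a)+o(1).
\end{align*}
Here $f_2:=(1-\chi_2^2)f_1-[\D,\chi_2]h_2$ vanishes for $|\sigma|\le a$, and $\|f_2\|'\le C$. The constants so far are independent of $a$.

Finally split $f_2=f^-+f^+$ according to the sign of $\sigma$. Solve $\D h^-=f^-$ on model (b) by Proposition \ref{invN}. Solve $\D h^+=f^+$ for $g[Y^+]$ on $\{\sigma\ge0\}$ by Lemma \ref{end}. In terms of the scale functions of these models,
\begin{align*}
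|h^-|_2\le C(a)R^{-2\delta}\ell^\delta,\qquad|h^+|_2\le C(a)\ell^{-\delta}.
\end{align*}
Put $\tilde h^\pm:=\chi(\pm X_0/\sqrt R)\,h^\pm$. On their supports $g_p$ is within $o(1)$ of the respective models. In the cutoff regions we have $|h^\pm|_2\le C(a)R^{-\delta}$, while $w\asymp R^{-\delta/2}$. Hence $\|\tilde h^\pm\|\le C(a)$ and $\D_p\tilde h^\pm=f^\pm+o(1)$ for fixed $a$.

The sum $\chi_1h_1+\tilde h_2+\tilde h^-+\tilde h^+$ solves the required equation up to an error of norm $O(a)+o(1)$, linear in $f$. Fix $a$ small, and then take $s_0$ large, so that this norm is at most $\frac12$. A Neumann series removes the error. All the operations used are regular.
\end{proof}

\section{Perturbation}\label{sec pert}
By Propositions \ref{error} and \ref{inv} and the estimate \eqref{quad}, we can apply the contraction principle to \eqref{expand} on a ball of radius $CR^{-3/2}$. For every $p$ we obtain a complete metric $g=g_p+h$ with
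\begin{align}\label{reduced}
\Ric(g)+\tfrac12\Lie_\xi g=\Omega:=\lambda\omega_S+\omega\big(R^{-1}(p_0,p_1)+\mu\big),
\end{align}
where $\xi=\xi(g)$ and
\begin{align}\label{size}
\|h\|+|\lambda|+|\mu|=O(R^{-3/2}).
\end{align}
The equation is elliptic, so $g$ is smooth. The iteration converges uniformly in $p$ and the inverse is regular. Hence $\lambda$ and $\mu$ are continuous in $p$, and so is $h$ in $C^2_{\rm loc}$.

We must choose $p$ so that $\Omega=0$. The coefficient $\lambda$ is the force on the center. The bound \eqref{size} is too weak to find its sign, so we use the Bianchi identity instead.

Let $\varphi$ equal $\varphi_S$ for $|X|\le L/8$ and $X_0$ for $|X|\ge L/4$, interpolated by a cutoff in between. Let $\mathcal A$ be the $g_0$-volume of a level set of $\sigma$. Using the metric $g$, define
\begin{align*}
\Theta:=\int_{|\sigma|\le1}\big\langle\Omega,\ 2\Hess\varphi-(\Delta\varphi)g\big\rangle.
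\end{align*}
This is a continuous function of $p$.

\begin{prop}\label{force}
We have $\Theta=\mathcal AR^{-2}\big(4H^2b+o(\eta)\big)$.
\end{prop}
\begin{proof}
The contracted Bianchi identity applied to \eqref{reduced} gives
\begin{align}\label{bianchi}
-\nabla^*\nabla\xi+\Ric(\xi)=2\dv\Omega-d\tr\Omega.
\end{align}
Pair this with $\nabla\varphi$, integrate by parts over $\{|\sigma|\le1\}$, and use $-\nabla^*\nabla\nabla\varphi=\nabla\Delta\varphi+\Ric(\nabla\varphi)$. With $\mathbf n$ the outward unit normal, we obtain
\begin{align}\label{greenid}
-\Theta=\int_{|\sigma|=1}\big(\langle\nabla_{\mathbf n}\xi,\nabla\varphi\rangle-\Hess\varphi(\mathbf n,\xi)\big)
+\int_{|\sigma|\le1}\big\langle\xi,\nabla\Delta\varphi+2\Ric(\nabla\varphi)\big\rangle.
\end{align}

In the boundary integral we may replace $(g,\xi)$ by $(g[Y^\pm],\nabla\zeta(Y^\pm))$, at a cost of $O(\mathcal AR^{-7/2})$. For these metrics and $\varphi=R\sigma$, the integrand at $\sigma=\pm1$ is $\pm Re^{-3n}\zeta''$. It vanishes at $\sigma=1$, since $Y^+$ is affine. For $Y^-$ we have
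\begin{align*}
\zeta''=4H^2be^{2H\sigma}+O(\eta^2),\qquad e^n=Re^{H\sigma}(1+O(\eta)),
\end{align*}
and the level set has volume $\mathcal Ae^{H\sigma}$. So the boundary integral is $-\mathcal AR^{-2}(4H^2b+O(\eta^2))$.

We show that the interior integral is quadratically small. Put
\begin{align*}
\epsilon:=\eta R^{-1}+R^{-3/2}w\ell^{-1}.
\end{align*}
We claim that on $\{|\sigma|\le1\}$,
\begin{align}\label{eps}
|\xi|+\ell|\nabla\xi|+\ell|\Ric|+\ell|\nabla\Delta\varphi|\le C\epsilon.
\end{align}
For $\xi$ and $\nabla\xi$ this follows from $\xi_p=O(\eta/R)$ and \eqref{size}. For $\Ric$ it then follows from \eqref{reduced}. The difference $\Delta_g\varphi-\Delta_{g_p}\varphi$ and $\ell$ times its derivative are $O(R^{-3/2}w\ell^{-1})$, so it remains to estimate $\Delta_{g_p}\varphi$.

For $|X|\ge L/8$, formula \eqref{lapsigma} and $\zeta(J)=0$ give $\Delta_{g_p}X_0=O(\eta/R)$. There $\varphi-X_0$ is $O(\beta^5)=O(R^{-5/3})$, by \eqref{phiS}. For $|X|\le2\beta$ we have $\Delta_{g_p}\varphi=0$. In the remaining region we write
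\begin{align*}
\Delta_{g_p}\varphi=(\Delta_{g_p}-\Delta_{g_S})X_0+(\Delta_{g_p}-\Delta_{g_S})(\varphi_S-X_0).
\end{align*}
Since $Z=O(R^{-1})$ and $\partial_{X_0}\zeta(Z)=O(\eta/R)$, formulas \eqref{lapsigma} and \eqref{phiS} bound this by $C(\eta R^{-1}+R^{-1}u\ell^{-1})\le C\epsilon$. This proves \eqref{eps}.

As $|\nabla\varphi|$ is bounded, the interior integral in \eqref{greenid} is at most
\begin{align*}
C\int\frac{\epsilon^2}\ell\le C\mathcal A\Big(\frac{\eta^2\log R}{R^2}+\frac1{R^3}\int_\beta^1\frac{d\ell}{\ell^2}+\frac1{R^3}\Big)
\le\frac{C\mathcal A}{R^2}\big(\eta^2\log R+R^{-2/3}\big).
\end{align*}
This is $o(\mathcal AR^{-2}\eta)$, because $\eta\asymp R^{-1/4}$.
\end{proof}

\begin{thm}\label{exist}
For every large $s_0$ there is a parameter $p$ for which $g$ is Ricci-flat. On the end of $M$ it satisfies $|g-g[Y^+]|=O(\ell^{-\delta})$. The slope $A$ of $Y^+$ satisfies $\mathcal Q(A)=0$ and tends to $A^+$ as $s_0\to\infty$.
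\end{thm}
\begin{proof}
By \eqref{size} and Proposition \ref{force}, the continuous map
\begin{align*}
p\longmapsto\Big((p_0,p_1)+R\mu,\ \frac{R^2\Theta}{4H^2\mathcal A}\Big)
\end{align*}
differs from the identity by $o(\eta)$ on the ball $|p|\le\eta$. By Brouwer's theorem it has a zero. At this zero, $\Omega=\lambda\omega_S$ and
\begin{align*}
0=\Theta=\lambda\int\big\langle\omega_S,\ 2\Hess\varphi_S-(\Delta\varphi_S)g\big\rangle.
\end{align*}
On the support of $\omega_S$, the metric $g$ is within $O(R^{-1})$ of the product metric on $S\times T^m$, in $C^2$ at the scale $\beta$. So the integral is positive, and $\lambda=0$.

Now $\Ric=-\frac12\Lie_\xi g$, and \eqref{bianchi} gives
\begin{align*}
\Delta|\xi|^2-\langle\xi,\nabla|\xi|^2\rangle=2|\nabla\xi|^2\ge0.
\end{align*}
Since $|\xi|=O(\ell^{-1})$ on the only end of $M$, the maximum principle gives $\xi=0$. Therefore $\Ric(g)=0$. The other assertions hold by construction.
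\end{proof}

\section{Convergence}\label{sec conv}
Denote by $d_\alpha$ the distance of $\G_\alpha$. A path of length $l$ starting at height $r$ changes $x$ by at most $l(r+l)^\alpha$. It follows that $\G_\alpha$ is a proper metric space with underlying set $[0,\infty)\times\R^4$. We take $(0,0)$ as its base point. We use two properties.
\begin{itemize}
\item[(G1)] The dilation $(r,x)\mapsto(\lambda r,\lambda^{1+\alpha}x)$ multiplies $d_\alpha$ by $\lambda$.
\item[(G2)] For each $r_1>0$, the map $(r,x)\mapsto(\max\{r,r_1\},x)$ does not increase lengths.
\end{itemize}

Let $(M,g)$ be given by Theorem \ref{exist}. The coordinate $x$ defines a locally Lipschitz map $M\to T^4$, which is surjective on fundamental groups. Let $\hat M$ be the induced $\Z^4$-cover. It is connected, complete and Ricci-flat.

\begin{thm}\label{cone}
The tangent cone at infinity of $\hat M$ is unique. It is $\G_\alpha$ with $\alpha=-A_x/A_n$, and
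\begin{align*}
\alpha\longrightarrow\frac{4\kappa-1}{7-10\kappa}\qquad(s_0\to\infty).
\end{align*}
\end{thm}
\begin{proof}
On the end put $r:=e^n/A_n$. After multiplying the other coordinates by constants, we have
\begin{align*}
g[Y^+]=dr^2+r^{-2\alpha}|dx|^2+r^{2A_z/A_n}dz^2+\sum_ir^{2A_i/A_n}d\theta_i^2.
\end{align*}
Since $\mathcal Q(A)=0$ and $A_x\ne0$, the ratios $A_z/A_n$ and $A_i/A_n$ are at most some $q\in(0,1)$. So the $(z,\theta)$-tori have diameter $O(r^q)$.

Given $\varepsilon>0$, choose $r_0$ such that $g$ and $g[Y^+]$ are $(1+\varepsilon)$-bi-Lipschitz on $\{r\ge r_0\}$, and redefine $r$ to be $r_0$ on the rest of $\hat M$. That part covers a compact set, so $|dx|$ is bounded there. Hence, for large $r_1$, the map
\begin{align*}
\pi:=(\max\{r,r_1\},x):\hat M\longrightarrow\G_\alpha
\end{align*}
is $(1+\varepsilon)$-Lipschitz. Its image is $r_1$-dense.

Conversely, let $o,o'\in\hat M$. By (G2), a path from $\pi(o)$ to $\pi(o')$ may be taken in $\{r\ge r_1\}$. Lift it with constant $(z,\theta)$, and join the ends of the lift to $o$ and $o'$. We obtain
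\begin{align*}
d(o,o')\le(1+\varepsilon)\,d_\alpha(\pi(o),\pi(o'))+C_\varepsilon\big(1+r(o)^q+r(o')^q\big).
\end{align*}
Now multiply distances by $\lambda$ and compose $\pi$ with the dilation (G1). On balls of a fixed radius the last term becomes $O(\lambda^{1-q})$. Letting $\lambda\to0$ and then $\varepsilon\to0$ proves the convergence to $\G_\alpha$. The limit of $\alpha$ is given by \eqref{Aplus}.
\end{proof}

\section{On the dimension of the limit spaces}\label{sec geom}
The following computation is the same as for the half-planes in \cite{PW,DHPW}.

\begin{prop}\label{dim}
The regular set of $\G_\alpha$ is $\{r>0\}$, and has dimension $5$. The singular set $\{r=0\}$ has Hausdorff dimension $4(1+\alpha)$. For every integer $j\ge0$, the Hausdorff dimension of $\G_\alpha\times\R^j$ is $j+\max\{5,4(1+\alpha)\}$.
\end{prop}
\begin{proof}
The set $\{r>0\}$ is a smooth Riemannian $5$-manifold. By (G1), the tangent cone at a boundary point is $\G_\alpha$ itself. It is homeomorphic to a closed half-space, so it is not Euclidean. Invariance under the Euclidean motions of $x$ and (G1) give
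\begin{align*}
d_\alpha\big((0,x),(0,x')\big)=C_\alpha|x-x'|^{1/(1+\alpha)},\qquad0<C_\alpha<\infty.
\end{align*}
So a ball of radius $t$ in $\{r=0\}\times\R^j$ has Lebesgue measure proportional to $t^{4(1+\alpha)+j}$. This exponent is therefore the Hausdorff dimension of that set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $m=7$ and $a_i=\frac17$. Then $\kappa=\frac37$ and $\dim\hat M=13$. In Theorem \ref{cone} we have $\alpha\to\frac5{19}$, so $4(1+\alpha)\to\frac{96}{19}\in(5,6)$. For large $s_0$ the assertion follows from Proposition \ref{dim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The function $\kappa\mapsto(4\kappa-1)/(7-10\kappa)$ maps $(\frac14,\frac12)$ onto $(0,\frac12)$. Given $\alpha\in(0,\frac12)$, fix $m$ and the $a_i$ realizing the corresponding $\kappa$. Theorem \ref{cone} gives complete Ricci-flat manifolds of dimension $m+6$ with tangent cones $\G_{\alpha_j}$ at infinity, where $\alpha_j\to\alpha$. This proves the first assertion.

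By (G2), $d_{\alpha_j}\to d_\alpha$ uniformly on compact subsets of $\{r>0\}$, and every point is within distance $r_1$ of $\{r\ge r_1\}$. Hence $\G_{\alpha_j}\to\G_\alpha$ in the pointed Gromov-Hausdorff topology. A diagonal sequence of rescaled manifolds proves the second assertion.

Finally, any real $d\ge5$ can be written as $d=j+4(1+\alpha)$ with an integer $j\ge0$ and $\alpha\in[\frac14,\frac12)$. Take products with $\R^j$ and apply Proposition \ref{dim}.
\end{proof}

We do not know the smallest dimension in which Theorem \ref{main1} holds.

\begin{thebibliography}{99}

\bibitem{AM}
V.~Agostiniani and L.~Mazzieri.
On the geometry of the level sets of bounded static potentials.
{\em Comm. Math. Phys.}, 355:261--301, 2017.

\bibitem{Anderson}
M.~T. Anderson.
Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem.
{\em Duke Math. J.}, 68:67--82, 1992.

\bibitem{AKL}
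M.~T. Anderson, P.~B. Kronheimer, and C.~LeBrun.
Complete Ricci-flat K\"ahler manifolds of infinite topological type.
{\em Comm. Math. Phys.}, 125:637--642, 1989.

\bibitem{CC1}
J.~Cheeger and T.~H. Colding.
On the structure of spaces with Ricci curvature bounded below. I.
{\em J. Differential Geom.}, 46:406--480, 1997.

\bibitem{CC2}
J.~Cheeger and T.~H. Colding.
On the structure of spaces with Ricci curvature bounded below. II.
{\em J. Differential Geom.}, 54:13--35, 2000.

\bibitem{CN}
T.~H. Colding and A.~Naber.
Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications.
{\em Ann. of Math. (2)}, 176:1173--1229, 2012.

\bibitem{DHPW}
X.~Dai, S.~Honda, J.~Pan, and G.~Wei.
Singular Weyl's law with Ricci curvature bounded below.
{\em Trans. Amer. Math. Soc. Ser. B}, 10, 2023.

\bibitem{DeTurck}
D.~M. DeTurck.
Deforming metrics in the direction of their Ricci tensors.
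{\em J. Differential Geom.}, 18:157--162, 1983.

\bibitem{ER}
R.~Emparan and H.~S. Reall.
Generalized Weyl solutions.
{\em Phys. Rev. D}, 65:084025, 2002.

\bibitem{FLW}
P.~Figueras, J.~Lucietti, and T.~Wiseman.
Ricci solitons, Ricci flow and strongly coupled CFT in the Schwarzschild Unruh or Boulware vacua.
{\em Classical Quantum Gravity}, 28:215018, 2011.

\bibitem{Hattori}
K.~Hattori.
The nonuniqueness of the tangent cones at infinity of Ricci-flat manifolds.
{\em Geom. Topol.}, 21:2683--2723, 2017.

\bibitem{HSVZ}
H.-J. Hein, S.~Sun, J.~Viaclovsky, and R.~Zhang.
Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface.
{\em J. Amer. Math. Soc.}, 35:123--209, 2022.

\bibitem{IK}
A.~Ishibashi and H.~Kodama.
Stability of higher-dimensional Schwarzschild black holes.
{\em Progr. Theoret. Phys.}, 110:901--919, 2003.

\bibitem{Israel}
W.~Israel.
Singular hypersurfaces and thin shells in general relativity.
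{\em Nuovo Cimento B}, 44:1--14, 1966.

\bibitem{KWY}
M.~Khuri, M.~Reiris, G.~Weinstein, and S.~Yamada.
Gravitational solitons and complete Ricci flat Riemannian manifolds of infinite topological type.
{\em Pure Appl. Math. Q.}, 20, 2024.
See also M.~Khuri, G.~Weinstein, and S.~Yamada,
5-dimensional space-periodic solutions of the static vacuum Einstein equations,
{\em J. High Energy Phys.}, 2020.

\bibitem{KN}
D.~Korotkin and H.~Nicolai.
A periodic analog of the Schwarzschild solution.
arXiv:gr-qc/9403029, 1994.

\bibitem{Myers}
R.~C. Myers.
Higher-dimensional black holes in compactified space-times.
{\em Phys. Rev. D}, 35:455--466, 1987.

\bibitem{Ozuch}
T.~Ozuch.
Positive Einstein metrics on infinitely many four-manifolds.
arXiv:2610.08052, 2026.

\bibitem{PW}
J.~Pan and G.~Wei.
Examples of Ricci limit spaces with non-integer Hausdorff dimension.
{\em Geom. Funct. Anal.}, 32:676--685, 2022.

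\end{thebibliography}
\end{document}
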